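\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\one}{\mathbf 1}
\newcommand{\bc}{\mathbf c}
\newcommand{\bK}{\mathbf K}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Nilpotent Waring--Goldbach Theorem]{The Waring--Goldbach Theorem in Nilpotent Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
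Let $g$ be a polynomial sequence through the identity in a torsion-free nilpotent group of any step. For all large $r$, we prove an asymptotic formula for the number of solutions of
\[
g(p_1)^{\pm1}\cdots g(p_r)^{\pm1}=\gamma
\]
in primes $p_i\le N$, and one with a power saving for integer variables. Beyond the abelian case, such a formula was known only in step two and for integer variables. The problem in higher step was raised by Ionescu, Magyar, Mirek and Szarek. It follows that in every nilpotent group, the elements $g(p)$ boundedly generate the subgroup that they generate.

The proof combines Gowers norm estimates for the Heath-Brown model of the von Mangoldt function with a Weyl inequality that holds in every unitary representation of the group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{polynomial sequence} in a nilpotent group is a sequence
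\[
g(n)=a_1^{P_1(n)}\cdots a_k^{P_k(n)},
\]
where the $a_i$ are group elements and the $P_i$ are integer-valued polynomials. We always assume that $P_i(0)=0$. Waring's problem asks which elements are products of a bounded number of terms of $g$, and in how many ways. For the group $\Z$, the answer is due to Hilbert, Hardy and Littlewood, Vinogradov, and Hua; see \cite{Hua}.

\begin{theorem}[Waring--Goldbach Theorem]
For each $k$ there are $r_0,q_0$ such that the following holds for $r\ge r_0$. Every large integer is a sum of $r$ $k$th powers, and every large integer congruent to $r$ modulo $q_0$ is a sum of $r$ $k$th powers of primes. The number of representations is asymptotic to a product of local densities.
\end{theorem}

We prove the corresponding theorem in nilpotent groups of every step. For an example, take the group of $m\times m$ unitriangular integer matrices, and let $g(n)$ be the product, for $i=1,\dots,m-1$ in this order, of the elementary matrices with entry $n^i$ in position $(i,i+1)$. Then $g(p_1)\cdots g(p_r)=\gamma$ is the system
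\[
\sum_{1\le l_i\le \dots\le l_{j-1}\le r}p_{l_i}^{\,i}\,p_{l_{i+1}}^{\,i+1}\cdots p_{l_{j-1}}^{\,j-1}=\gamma_{ij},\qquad 1\le i<j\le m .
\]
The associated exponential sums do not factor into sums in one variable.

\smallskip
To state the result we choose coordinates. Let $\fg$ be a real nilpotent Lie algebra of dimension $d$, made into a group by the Baker--Campbell--Hausdorff (BCH) formula. Let $\kappa$ be a common denominator of the finitely many coefficients that occur in this formula. Fix a lattice $\Gamma\subset\fg$ whose Lie brackets lie in $\kappa\Gamma$. In a basis of $\Gamma$ the group law is a polynomial with integer coefficients. So $\Gamma$ is a group, and reduction modulo $q$ is a homomorphism. We consider
\begin{equation}\label{e:g}
g(n)=nY_1+n^2Y_2+\cdots,\qquad\text{where finitely many $Y_k\in\Gamma$ generate }\fg .
\end{equation}
Every polynomial sequence in a torsion-free nilpotent group has this form. Indeed, in the Mal'cev completion $\log g(n)$ is a polynomial with rational coefficients $Y_k$. Let $\fg$ be the algebra that they generate, and let $\Gamma$ be the $\Z$-span of the brackets of $\ell\ge1$ of the $Y_k$, each multiplied by $\kappa^{1-\ell}$.

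Let $\fg_k$ be the span of the brackets $[Y_{i_1},[Y_{i_2},\dots,Y_{i_\ell}]]$ with $i_1+\dots+i_\ell=k$. Let $|\cdot|$ be the sup norm on $\fg_k$ in a basis of $\Gamma_k\coloneqq\Gamma\cap\fg_k$, and put
\[
B_M\coloneqq\Bigl\{\sum_k x_k: x_k\in\fg_k,\ |x_k|\le M^k\Bigr\}.
\]
We normalize Lebesgue measure so that $\Gamma$ has covolume one. The volume of $B_M$ is a polynomial in $M$, so $|B_M|\approx M^\nu$ for $M\ge1$, with $\nu$ an integer.

Fix signs $\epsilon_1,\dots,\epsilon_r$. Let the weight $w$ be either $1$ or $\Lambda'$, the von Mangoldt function restricted to the primes. Set
\[
F(n_1,\dots,n_r)\coloneqq g(n_1)^{\epsilon_1}\cdots g(n_r)^{\epsilon_r},\qquad
R_N(\gamma)\coloneqq\sum_{n\in[N]^r:\ F(n)=\gamma}w(n_1)\cdots w(n_r).
\]
Let $\Omega$ be the profinite integers $\widehat\Z$ if $w=1$, and their group of units if $w=\Lambda'$. The \emph{singular series} $\fS$ is the density on $\widehat\Gamma\coloneqq\Gamma\otimes\widehat\Z$ of $F(n)$, for $n$ uniform in $\Omega^r$. The \emph{singular integral} $J_N$ is the density on $\fg$ of $F(t)$, for $t$ uniform in $[0,N]^r$.

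\begin{theorem}\label{t:main}
There is $r_0=r_0(\Gamma,g)$ such that the following holds for every $r\ge r_0$ and every choice of signs. The densities $\fS$ and $J_N$ exist and are continuous, and $J_N\lesssim N^{-\nu}$. Uniformly in $\gamma\in\Gamma$ and $N\ge2$,
\begin{equation}\label{e:main}
R_N(\gamma)=N^r\,\fS(\gamma)\,J_N(\gamma)+
\begin{cases}
O(N^{r-\nu-c})& \text{if } w=1,\\
O_A\bigl(N^{r-\nu}(\log N)^{-A}\bigr)& \text{if } w=\Lambda',
\end{cases}
\end{equation}
for some $c>0$ and every $A>0$.
\end{theorem}

When there are no inverses, the main term dominates near any generic real solution, subject to a single congruence.

\begin{corollary}\label{c:waring}
Let all signs be $+1$. There are $q_0$ and $r_1$ such that for every $r\ge r_1$, and every $t\in(0,1)^r$ outside a proper algebraic subset, there is $\eta>0$ with the following property. Let $N$ be large and let $\gamma\in\Gamma\cap(F(Nt)+B_{\eta N})$. If $F(n)\equiv\gamma\pmod{q_0}$ has a solution $n\in\Omega^r$, then $R_N(\gamma)\approx N^{r-\nu}$.
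\end{corollary}

When inverses are allowed, no condition remains, and the group may have torsion.

\begin{corollary}\label{c:easier}
Let $g$ be a polynomial sequence in any nilpotent group. There is $r$ such that every element of the subgroup generated by $\{g(p):p\text{ prime}\}$ is a product of at most $r$ factors $g(p)^{\pm1}$.
\end{corollary}

We have not tried to make $r_0$ small. For primes, the constant in \eqref{e:main} is ineffective because of Siegel's theorem.

\medskip
Larsen and Nguyen \cite{LN} introduced Waring's problem for unipotent groups. They solved it over the integers of totally imaginary number fields, and treated the version with inverses more generally. Hu \cite{Hu} studied the problem over $\Z$, without inverses, in Heisenberg groups. These results are qualitative. The closest earlier work is by Ionescu, Magyar, Mirek and Szarek \cite{IMMS2}, who obtained the asymptotic formula in the universal group of step two, for integer variables and alternating signs. It rests on the Weyl inequality of \cite{IMW}, which comes from applying the method of Davenport and Birch to explicit formulas in step two. The Weyl inequality and the associated Waring problem in step three and higher are posed in \cite[\S1.4.3]{IMMS1}. We know of no earlier result with prime variables in a noncommutative group. The smoothing of the local densities by repeated convolution is familiar from \cite{RS} over $\R$ and from \cite{GH} over the $p$-adic fields; we prove the form that we need.

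\bigskip
We regard $N^{-r}R_N$ as a convolution of $r$ copies of
\[
K_w\coloneqq\frac1N\sum_{n\in[N]}w(n)\one_{g(n)}
\]
and its reflection, where $\one_x$ is the point mass at $x$. Operator norms are submultiplicative under convolution, and this replaces the factorization of exponential sums. Two estimates are needed.

The first comes from the proof of the Wiener--Wintner theorem along the primes by Fornal, Fragkos, Krause, Lacey, Mousavi and Sun \cite{FFKLMS}. Their idea is to control an operator by a Gowers norm of its weight, and then to use the Heath-Brown model \cite{HB}
\[
\Lambda_{\le T}\coloneqq\sum_{q\le T}\frac{\mu(q)}{\phi(q)}c_q ,
\]
whose pieces of fixed complexity have Gowers norms that decay like a power. No Fourier transform of the operator is involved, so the idea applies to noncommutative groups. It reduces the primes to arithmetic progressions of small step.

The second estimate carries the same model over to the group. Ramanujan sums formed from the subgroups $q\Gamma$ give a kernel $\Pi_Q$ of complexity $Q$, and we prove that
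\[
\|K_1-K_1*\Pi_Q\|_{\op}\lesssim Q^{-c}.
\]
As in \cite{GT,IMMS1}, the proof descends the central series. It needs no formula for a long word, and no estimate of the rank of a system of forms. Van der Corput's inequality is used to produce iterated commutators, and a tensor product then removes the center exactly.

\subsection{Notation}
We write $e(t)=e^{2\pi it}$, $[N]=\{1,\dots,N\}$, and $\|t\|_\T$ for the distance from $t$ to $\Z$. The functions $\mu,\phi,\tau$ are those of M\"obius and Euler and the divisor function, and
\[
c_q(n)=\sum_{a\in(\Z/q\Z)^\times}e(an/q)=\sum_{b\mid(q,n)}\mu(q/b)\,b .
\]
Implied constants may depend on $\Gamma$, $g$ and $r$, and $X\approx Y$ means $X\lesssim Y\lesssim X$. The value of $c>0$ may change from one statement to the next.

For a finitely supported $\alpha\colon\Gamma\to\mathbb C$ and a unitary representation $\pi$, put $\pi(\alpha)=\sum_x\alpha(x)\pi(x)$. Let $\|\alpha\|_\op$ be the norm of this operator in the regular representation. Then
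\begin{equation}\label{e:young}
\|\alpha*\beta\|_2\le\min\bigl(\|\alpha\|_\op\|\beta\|_2,\ \|\alpha\|_2\|\beta\|_\op\bigr),\qquad
\|\alpha*\beta\|_\infty\le\|\alpha\|_2\|\beta\|_2 .
\end{equation}
We write $K_I$ for $K_w$ when $w$ is the indicator of $I\subset[N]$.

\subsection{Graded Groups}
Call $(\Gamma,g)$ \emph{graded} if $\fg=\fg_1\oplus\dots\oplus\fg_D$ and $\Gamma=\Gamma_1\oplus\dots\oplus\Gamma_D$. We assume this until Step 5 of \S\ref{s:proof}. Then $t\circ x\coloneqq\sum t^kx_k$ is an automorphism for $t>0$, we have $g(tn)=t\circ g(n)$, and $B_M$ is a box. The subgroup $\Gamma_D$ is central, and $\Gamma/\Gamma_D$ is graded. The difference $(xy)_k-x_k-y_k$ is an integer polynomial of weight $k$, and each of its monomials involves both $x$ and $y$. The cosets of the normal subgroup $q\Gamma$ are its additive cosets. Note that $g^{-1}=-g$ also satisfies \eqref{e:g}.

Let $E_{q,M}$ be the uniform probability measure on $q\Gamma\cap B_M$. If $\alpha$ is supported in $B_L$, and $\bar\alpha$ is its image in $\Gamma/q\Gamma$, then by Lemma \ref{l:ball}
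\begin{equation}\label{e:inv}
\|\alpha*E_{q,M}\|_1+\|E_{q,M}*\alpha\|_1\lesssim\|\bar\alpha\|_1+\|\alpha\|_1\frac{L+q}{M}.
\end{equation}

A polynomial $G\colon\R\to\fg$ has \emph{order} $j$ if its $\fg_k$ component has degree at most $k-j$, and vanishes for $k<j$. Orders add under brackets, and $g$ has order $0$. Define $\partial_hG(t)\coloneqq G(t+h)G(t)^{-1}$. If $G$ has order $j$, then $G'(t)\coloneqq G(t+h)-G(t)$ has order $j+1$. The product $(G+G')G^{-1}$ vanishes when $G'=0$ and equals $G'$ when $G=0$. So the BCH formula gives
\begin{equation}\label{e:der}
\partial_hG=G'+(\text{brackets, each containing both $G$ and $G'$}).
\end{equation}
In particular $\partial_hG$ has order $j+1$.

\subsection{Gowers Norms}
Let $\triangle_hw(n)=w(n+h)\overline{w(n)}$. For $w$ supported in $[N]$, the norm $\|w\|_{U^s[N]}$ is the $2^s$th root of $\sum_{n,h_1,\dots,h_s}\triangle_{h_1}\cdots\triangle_{h_s}w(n)$, normalized so that the indicator of $[N]$ has norm one. The next inequality plays the role that the $U^3$ control of Wiener--Wintner averages plays in \cite{FFKLMS}.

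\begin{proposition}\label{p:control}
For every $w\colon[N]\to\mathbb C$ and every unitary representation $\pi$,
\[
\|\pi(K_w)\|\lesssim\|w\|_{U^{D+1}[N]}.
\]
\end{proposition}

\begin{proof}
Since $\|X\|^2=\|XX^*\|$, we have
\[
\Bigl\|\sum_nw(n)\pi(g(n))\Bigr\|^2\le\sum_{|h|<N}\Bigl\|\sum_n\triangle_hw(n)\,\pi(\partial_hg(n))\Bigr\|.
\]
Use this $D$ times, with the Cauchy--Schwarz inequality in the shifts:
\[
\|\pi(K_w)\|^{2^D}\lesssim N^{-D-1}\sum_{|h_1|,\dots,|h_D|<N}\Bigl\|\sum_n\triangle_{h_D}\cdots\triangle_{h_1}w(n)\,\pi(\partial_{h_D}\cdots\partial_{h_1}g(n))\Bigr\| .
\]
The $D$-fold derivative of $g$ has order $D$, so it does not depend on $n$ and can be removed. One more application of Cauchy--Schwarz bounds the right side by $O(\|w\|_{U^{D+1}[N]}^{2^D})$.
\end{proof}

\section{$U^s$ Norms of the Heath-Brown Model}\label{s:HB}

We need the fixed complexity estimate of \cite[\S2]{FFKLMS} for all Gowers norms; see also \cite{FK}. The exponent matters in \cite{FFKLMS}. Here any power is enough, and a short form of their count gives one.

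\begin{proposition}\label{p:fixed}
Let $s\ge2$, $1\le T\le R$, $N\ge R^{2^{s+2}}$, and $|\beta_q|\le\mu(q)^2/\phi(q)$. Then
\[
\Bigl\|\sum_{T<q\le R}\beta_qc_q\Bigr\|_{U^s[N]}\lesssim_s T^{-1/2^s}.
\]
\end{proposition}

\begin{proof}
Expand the $2^s$th power as a sum over tuples $(q_\omega)_{\omega\in\{0,1\}^s}$ of squarefree integers. Let $m$ be the least common multiple of the $q_\omega$, so $T<m\le R^{2^s}$. The function $\prod_\omega c_{q_\omega}(n+\omega\cdot h)$ has period $m$ and is bounded by $R^{2^s}$. It is averaged over the lattice points of the dilate by $N$ of a fixed convex body. We may replace this average by the mean over $(\Z/m\Z)^{s+1}$, with a total error $O(R^{3\cdot2^s}/N)=O(1/T)$.

The mean is a product over the primes $p\mid m$. With $S=\{\omega:p\mid q_\omega\}$, the factor at $p$ is the number of solutions of
\[
\sum_{\omega\in S}a_\omega\,(1,\omega)=0,\qquad a_\omega\in\mathbb F_p^\times .
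\]
Any three distinct vectors $(1,\omega)$ are linearly independent over $\mathbb F_p$, because some coordinate separates one of them from the other two. So there are no solutions if $|S|\le3$, and at most $(p-1)^{|S|-3}$ otherwise. The coefficients contribute at most $(p-1)^{-|S|}$ at $p$. The whole sum is therefore
\[
\lesssim T^{-1}+\sum_{m>T}\frac{\tau(m)^{2^s}}{\phi(m)^3}\lesssim_s T^{-1}.\qedhere
\]
\end{proof}

We now compare the model with the primes. Let $z=\exp((\log N)^{1/10})$, let $W=\prod_{p<z}p$, and let $\Lambda_z(n)=\frac{W}{\phi(W)}\one_{(n,W)=1}$. The one deep result that we use is
\begin{equation}\label{e:leng}
\|\Lambda-\Lambda_z\|_{U^s[N]}\lesssim_{s,A}(\log N)^{-A}\qquad\text{for all } s\ge2,\ A>0 .
\end{equation}
This is due to Leng \cite[\S5]{Leng}. It uses the inverse theorem of \cite{LSS}, and the bound for the Siegel zero correction in \cite[\S2]{TT}. A comparison of the following kind, in a weaker norm, appears in \cite{KMTT}.

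\begin{proposition}\label{p:model}
Let $s\ge2$, $A,B\ge1$ and $1\le T\le(\log N)^B$. On $[N]$ we have $\Lambda'=\Lambda_{\le T}+w_1+w_2$, where
\[
\|w_1\|_{U^s[N]}\lesssim_{s,B}(\log N)\,T^{-1/2^s},\qquad \E_{n\in[N]}|w_2(n)|\lesssim_{A,B}(\log N)^{-A}.
\]
\end{proposition}

\begin{proof}
We may take $N$ large, so that $T<z$. Put $u=\lfloor(\log N)^{1/10}\rfloor$, and let $\mathcal D$ be the set of divisors of $W$ with at most $u$ prime factors. Then
\[
\frac W{\phi(W)}\sum_{b\mid W,\ b\notin\mathcal D}\frac1b\lesssim(\log z)\,2^{-u}\prod_{p<z}\Bigl(1+\frac2p\Bigr)\lesssim 2^{-u}(\log z)^3\eqqcolon\zeta ,
\]
and $\zeta$ is smaller than any negative power of $\log N$. By the Bonferroni inequalities,
\[
\Lambda^\flat(n)\coloneqq\frac W{\phi(W)}\sum_{b\in\mathcal D}\mu(b)\one_{b\mid n}
\qquad\text{satisfies}\qquad \E_{n\in[N]}|\Lambda_z-\Lambda^\flat|\lesssim\zeta .
\]
Since $\one_{b\mid n}=b^{-1}\sum_{q\mid b}c_q(n)$, we have $\Lambda^\flat=\sum_q\beta_qc_q$, where $q\mid W$, $q\le z^u=N^{o(1)}$, and
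\[
\beta_q=\frac W{\phi(W)}\sum_{b\in\mathcal D,\ q\mid b}\frac{\mu(b)}b .
\]
Thus $|\beta_q|\lesssim(\log z)^2/q$. Extending the sum to all $b\mid W$ shows that $\beta_q=\mu(q)/\phi(q)+O(\zeta)$.

Take $w_1=\Lambda-\Lambda_z+\sum_{q>T}\beta_qc_q$, and apply \eqref{e:leng} and Proposition \ref{p:fixed}. What remains is
\[
w_2=(\Lambda'-\Lambda)+(\Lambda_z-\Lambda^\flat)+\Bigl(\sum_{q\le T}\beta_qc_q-\Lambda_{\le T}\Bigr).
\]
Its absolute value has mean $O(N^{-1/3}+T^2\zeta)$.
\end{proof}

\section{A Weyl Inequality in Every Step}\label{s:weyl}

The main result of this section says that a vector which is not nearly annihilated by $K_I$ is partly invariant under a large ball in a subgroup of small index.

\begin{proposition}\label{p:weyl}
There is $C=C(\Gamma,g)\ge1$ with the following property. Let $0<\delta\le1/2$, let $M=\delta^CN$, and let $I\subset[N]$ be an arithmetic progression. For every unitary representation $\pi$ and every vector $v$,
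\begin{equation}\label{e:weyl}
\|\pi(K_I)v\|^2\le\delta^2\|v\|^2+\delta^{-C}\sum_{q\le\delta^{-C}}\|\pi(E_{q,M})v\|^2 .
\end{equation}
\end{proposition}

Since $\delta\le1/2$, constants can be absorbed into powers of $\delta$. We first treat the top layer.

\begin{lemma}\label{l:center}
Suppose that $\pi(z)=e(\theta(z))$ for $z\in\Gamma_D$, where $\theta$ is a real linear form. Suppose that $\|\pi(K_I)\|\ge\delta$, and that $N$ exceeds a sufficiently large power of $1/\delta$. Then there is a positive integer $q\le\delta^{-O(1)}$ such that
\[
\|\theta(z)\|_\T\le\delta^{-O(1)}|z|\,N^{-D}\qquad\text{for all }z\in q\Gamma_D .
\]
\end{lemma}

\begin{proof}
We have $|I|\ge\delta N$, so $I$ has step $a\le2/\delta$. The operator $X=\E_{n\in I}\pi(g(n))$ has norm at least $\delta$.

\medskip
\textit{\textbf{Step 1:} Derivatives that produce commutators.}
If $G$ has order $j$, let $\sigma_k(G)$ be the coefficient of $t^{k-j}$ in its $\fg_k$ component. When $j\ge1$, the brackets in \eqref{e:der} have order at least $j+2$. Hence, regarding $\partial_hG$ as having order $j+1$,
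\begin{equation}\label{e:symbol}
\sigma_k(\partial_hG)=(k-j)\,h\,\sigma_k(G).
\end{equation}
When $G=g$, the brackets with a single $G'$ also contribute. We get $\sigma_k(\partial_hg)=hY_k'$, where $Y_k'$ is $kY_k$ plus a fixed combination of brackets of two or more of the $Y_l$. By \eqref{e:symbol},
\begin{equation}\label{e:first}
\partial_{h_i}\cdots\partial_{h_1}g\equiv(i-1)!\,h_1\cdots h_i\,Y_i'\pmod{\textstyle\bigoplus_{k>i}\fg_k}.
\end{equation}

Next let $Z\in\bigoplus_{k\ge j}\fg_k$ with $j\ge1$, and let $\epsilon=\pm1$. The polynomial
\[
G(t)=g(t)^\epsilon Zg(t)^{-\epsilon}=\exp(\epsilon\ad g(t))Z
\]
has order $j$. Moreover $\sigma_{j+i}(G)=L_i^\epsilon Z_j$, where $L_i^\epsilon$ is the coefficient of $t^i$ in $\exp(\epsilon\ad g(t))$. For $i\ge1$, this operator is $\epsilon\ad Y_i$ plus a combination of products of two or more of the $\ad Y_l$. By \eqref{e:symbol},
\begin{equation}\label{e:next}
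\partial_{h_i}\cdots\partial_{h_1}G\equiv i!\,h_1\cdots h_i\,L_i^\epsilon Z_j\pmod{\textstyle\bigoplus_{k>j+i}\fg_k}.
\end{equation}

Now fix positive integers $i_1,\dots,i_\ell$ with sum $D$. Consider the word
\[
V=g(n_1)^{\varsigma_1}\cdots g(n_\ell)^{\varsigma_\ell},\qquad \varsigma_m=(-1)^{\ell-m}.
\]
Differentiate $i_\ell$ times in $n_\ell$, then $i_{\ell-1}$ times in $n_{\ell-1}$, and so on. If $U$ does not depend on the variable, then $\partial_h(UG)=U(\partial_hG)U^{-1}$ and $\partial_h(UGU^{-1})=U(\partial_hG)U^{-1}$. So \eqref{e:first} describes the first stage, and \eqref{e:next} describes each later one. After all $D$ derivatives the word becomes the central element $h_1\cdots h_D\,z$, where $z=z(i_1,\dots,i_\ell)$ is a positive multiple of
\[
L^{\varsigma_1}_{i_1}\cdots L^{\varsigma_{\ell-1}}_{i_{\ell-1}}Y'_{i_\ell}.
\]
Taking all $h_m=1$ shows that $z\in\Gamma_D$. Also, $z$ is a nonzero multiple of $[Y_{i_1},[\dots,Y_{i_\ell}]]$ plus a combination of longer brackets of weight $D$. By downward induction on $\ell$, the vectors $z(i_1,\dots,i_\ell)$ span $\fg_D$.

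\medskip
\textit{\textbf{Step 2:} Van der Corput's inequality.}
Let $H=\lfloor\eta|I|\rfloor$, where $\eta$ is a small multiple of $\delta^{D2^D}$. Let $h=a(h'-h'')$, with $h',h''$ independent and uniform in $[H]$. Let $G(n)$ be any $\Gamma$-valued function, which may depend on further random variables independent of $n,h',h''$. With $n$ uniform in $I$, we claim that
\begin{equation}\label{e:vdc}
\|\E\,\pi(G(n))\|^2\le\|\E\,\pi(\partial_hG(n))\|+O(\eta).
\end{equation}
Indeed, put $S=\E_{h'}\pi(G(n+ah'))$. Shifting $n$ gives $\E S=\E\pi(G(n))+O(\eta)$ and $\E SS^*=\E\pi(\partial_hG(n))+O(\eta)$. Cauchy--Schwarz gives $\|\E S\|^2\le\|\E SS^*\|$.

Let $n_1,\dots,n_\ell$ be independent and uniform in $I$. Then $\E\pi(V)$ is an alternating product of $X$ and $X^*$, so its norm is $\|X\|^\ell\ge\delta^D$. Apply \eqref{e:vdc} once for each derivative in Step 1. With $\alpha=a^D\theta(z)$, we obtain
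\[
\Bigl|\E\,e\Bigl(\alpha\prod_{m=1}^D(h_m'-h_m'')\Bigr)\Bigr|\gtrsim\delta^{D2^D}.
\]

\medskip
\textit{\textbf{Step 3:} Diophantine approximation.}
Sum the geometric series in $h'_D$. For a proportion $\delta^{O(1)}$ of the tuples $(k_1,\dots,k_{D-1})\in[H]^{D-1}$, we find that $\|\alpha k_1\cdots k_{D-1}\|_\T\le\delta^{-O(1)}/H$.

Recall Vinogradov's lemma \cite[Lemma 3.2]{GT}. If $0<\rho<1/2$, $\varepsilon\le\rho/4$, and $\|\beta k\|_\T\le\varepsilon$ for at least $\rho H$ values of $k\in[H]$, then $\|q\beta\|_\T\lesssim\varepsilon\rho^{-O(1)}/H$ for some $1\le q\lesssim\rho^{-O(1)}$. Apply it to $k_{D-1},\dots,k_1$ in turn, each time fixing $q$ by the pigeonhole principle. As $H\ge\delta^{O(1)}N$, we get $q_z\le\delta^{-O(1)}$ with
\[
\|q_za^D\theta(z)\|_\T\le\delta^{-O(1)}N^{-D}.
\]
The finitely many vectors $z$ generate a subgroup of finite index in $\Gamma_D$. Take $q$ to be the product of this index, $a^D$, and all the $q_z$.
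\end{proof}

\begin{proof}[Proof of Proposition \ref{p:weyl}]
We use induction on $D$; the statement holds for the trivial group. Both sides of \eqref{e:weyl} are finite linear combinations of values of the positive definite function $x\mapsto\langle\pi(x)v,v\rangle$. By the Krein--Milman theorem, we may assume that $\pi$ is irreducible and $\|v\|=1$. By Schur's lemma, $\Gamma_D$ acts by a character $e(\theta(\cdot))$.

We may also assume that $\|\pi(K_I)v\|\ge\delta$, and that $N\ge\delta^{-C}$, since otherwise $E_{1,M}=\one_0$. It suffices to find $q\le\delta^{-C}$ with $\|\pi(E_{q,M})v\|^2\ge\delta^C$. The exponents $O(1)$ below do not depend on $C$, which is chosen last. Let $q_1$ be given by Lemma \ref{l:center}.

\medskip
\textit{\textbf{Step 1:} A representation with the opposite central character.}
Let $\rho$ be the action of $\Gamma$ by left translation on the functions $\xi$ with $\xi(x+z)=e(\theta(z))\xi(x)$ for $z\in\Gamma_D$, with the norm of $\ell^2(\Gamma/\Gamma_D)$. Then $\rho(z)=e(-\theta(z))$ for $z\in\Gamma_D$. Let $\xi$ be the unit vector proportional to
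\[
x\mapsto e(\theta(x_D))\prod_{k<D}\one_{|x_k|\le N^k}.
\]
We claim that for $0<\varepsilon\le1$,
\begin{equation}\label{e:xi}
\|\rho(y)\xi-\xi\|\le\delta^{-O(1)}\varepsilon^{1/2}\qquad\text{for all }y\in q_1\Gamma\cap B_{\varepsilon N}.
\end{equation}
If $\varepsilon N<1$, then $y=0$. Otherwise, translation by $y$ changes a proportion $O(\varepsilon)$ of the support of $\xi$ in $\Gamma/\Gamma_D$. On the support, $(y^{-1}x)_D-x_D$ lies in $q_1\Gamma_D$ and has size $O(\varepsilon N^D)$. So the phase changes by at most $\delta^{-O(1)}\varepsilon$, which proves \eqref{e:xi}.

\medskip
\textit{\textbf{Step 2:} Passing to the quotient.}
The $\fg_k$ component of $g(n')^{-1}g(n)$ is homogeneous of degree $k$ in $(n,n')$, and vanishes when $n=n'$. So if $n\equiv n'\pmod{q_1}$ and $|n-n'|\le\varepsilon^DN$, this element lies in $q_1\Gamma\cap B_{O(\varepsilon N)}$. By \eqref{e:xi}, we can split $I$ into $L\le\delta^{-O(1)}$ progressions, on each of which $\rho(g(n))\xi$ varies by at most $\delta/4$. By the pigeonhole principle, one of them satisfies
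\[
\|\pi(K_{I'})v\|\ge\frac{\delta|I'|}{2N},\qquad \frac{|I'|}N\ge\frac\delta{4L}.
\]
Put $\pi'=\pi\otimes\rho$ and $v'=v\otimes\xi$. Then $\|\pi'(K_{I'})v'\|\ge\delta^2/(16L)\eqqcolon2\delta_1$.

The representation $\pi'$ is trivial on $\Gamma_D$, and each $E_{q,M}$ projects to the corresponding measure on $\Gamma/\Gamma_D$. Apply the induction hypothesis with parameter $\delta_1$. It gives $q_2\le\delta^{-O(1)}$, $M_2\ge\delta^{O(1)}N$ and $\delta_2\ge\delta^{O(1)}$ with
\[
\|\pi'(E_{q_2,M_2})v'\|\ge\delta_2 .
\]

\medskip
\textit{\textbf{Step 3:} Removing the second factor.}
Let $q=q_1q_2$. The image of $\one_0-E_{q,M}$ modulo $q_2$ is zero. So \eqref{e:inv} gives
\[
\|E_{q_2,M_2}-E_{q_2,M_2}*E_{q,M}\|_1\lesssim\frac{M+q_2}{M_2}\le\delta^{C-O(1)}.
\]
For large $C$, it follows that $\|\pi'(E_{q,M})v'\|\ge\delta_2/2$. Also, by \eqref{e:xi} with $\varepsilon=\delta^C$, we have $\|\rho(y)\xi-\xi\|\le\delta_2/4$ on the support of $E_{q,M}$. Hence $\|\pi(E_{q,M})v\|\ge\delta_2/4$, which suffices when $C$ is large.
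\end{proof}

\section{The Heath-Brown Model on the Group}\label{s:group}

Let $u_b$ be the Haar probability measure of $b\widehat\Gamma$. These measures are central, and $u_b*u_{b'}=u_{(b,b')}$. By M\"obius inversion, the Ramanujan sums $\bc_q\coloneqq\sum_{b\mid q}\mu(q/b)u_b$ satisfy
\begin{equation}\label{e:ram}
\bc_q*\bc_{q'}=\one_{q=q'}\,\bc_q,\qquad\sum_{q\mid m}\bc_q=u_m .
\end{equation}
We localize them to a ball. For $2\le Q\le N^{1/24}$, define
\[
P_{q,M}\coloneqq\sum_{b\mid q}\mu(q/b)E_{b,M},\qquad \Pi_Q\coloneqq\sum_{q\le Q}P_{q,\,N/Q^{12}} .
\]
Then $\|\Pi_Q\|_1\le Q^2$. In Lemma \ref{l:pi} we check that for every $\pi$, every $\varepsilon>0$, and every $q\le Q$,
\begin{equation}\label{e:pi}
\|\pi(\Pi_Q)\|\lesssim_\varepsilon Q^\varepsilon,\qquad\|E_{q,N/Q}-E_{q,N/Q}*\Pi_Q\|_1\lesssim Q^{-8}.
\end{equation}

\begin{proposition}\label{p:smooth}
There is $c>0$ such that for every unitary representation $\pi$, every progression $I\subset[N]$, and $2\le Q\le N^{1/24}$,
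\begin{equation}\label{e:smooth}
\|\pi(K_I-K_I*\Pi_Q)\|\lesssim Q^{-c}.
\end{equation}
If in addition $Q\le(\log N)^B$, then
\begin{equation}\label{e:smoothp}
\|\pi(K_{\Lambda'}-K_{\Lambda'}*\Pi_Q)\|\lesssim_B(\log N)\,Q^{-c}.
\end{equation}
\end{proposition}

\begin{proof}
For bounded $Q$ both bounds are trivial. Otherwise, apply \eqref{e:weyl} with $\delta=Q^{-1/C}$ to the vector $v-\pi(\Pi_Q)v$, where $\|v\|=1$. By \eqref{e:pi}, the right side is $O(Q^{2\varepsilon-2/C}+Q^{-14})$. This proves \eqref{e:smooth}, say with exponent $c_1\le1$.

For the primes, use Proposition \ref{p:model} with $s=D+1$ and $T=Q^{c_1/4}$. By the formula for $c_q$, the model $\Lambda_{\le T}$ is a combination of indicators of progressions, and the absolute values of the coefficients sum to $O(T^2)$. By \eqref{e:smooth}, it contributes $O(Q^{-c_1/2})$. By Proposition \ref{p:control} and \eqref{e:pi}, the terms $w_1$ and $w_2$ contribute
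\[
\lesssim Q^\varepsilon\bigl((\log N)\,T^{-1/2^{D+1}}+(\log N)^{-A}\bigr).
\]
Take $\varepsilon$ small and $A$ large.
\end{proof}

Write $K^+_w=K_w$, and let $K^-_w$ be the same kernel for the sequence $g^{-1}$. Proposition \ref{p:smooth} applies to both. It implies an analogue of Hua's lemma with no loss of $N^\varepsilon$.

\begin{proposition}\label{p:hua}
There is $m_0$ such that for $m\ge m_0$ and all signs,
\[
\|K_1^{\pm}*\dots*K_1^{\pm}\|_2\lesssim_m N^{-\nu/2}\qquad(m\text{ factors}).
\]
\end{proposition}

\begin{proof}
Take $N$ large, and let $2^J\le N^{1/24}<2^{J+1}$. Write each factor $K$ as $\sum_{j=0}^JK^{(j)}$, where
\[
K^{(0)}=K*\Pi_2,\qquad K^{(j)}=K*(\Pi_{2^{j+1}}-\Pi_{2^j})\quad(0<j<J),\qquad K^{(J)}=K-K*\Pi_{2^J}.
\]
By \eqref{e:smooth}, $\|K^{(j)}\|_\op\lesssim2^{-cj}$. For some constant $C_1$, we also have $\|K^{(j)}\|_2\lesssim2^{C_1j}N^{-\nu/2}$. This follows from $\|E_{b,M}\|_2=\#(b\Gamma\cap B_M)^{-1/2}$, together with $\|K\|_2\le1$ when $j=J$.

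Consider a product of $m$ pieces, with indices $j_1,\dots,j_m$. In \eqref{e:young}, use the $\ell^2$ norm for a piece of least index, and the operator norm for the others. The $\ell^2$ norm of the product is
\[
\lesssim N^{-\nu/2}\,2^{(C_1+c)\min_i j_i}\prod_{i}2^{-cj_i}\le N^{-\nu/2}\prod_i2^{-(c-(C_1+c)/m)j_i}.
\]
This is summable once $m>(C_1+c)/c$.
\end{proof}

\section{Proof of the Waring--Goldbach Theorem}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
In the first four steps $(\Gamma,g)$ is graded. Let
\[
\bK\coloneqq K_w^{\epsilon_1}*\dots*K_w^{\epsilon_r}=N^{-r}R_N .
\]
Take $r\ge2m_0+1$, and assume that $Q\le(\log N)^B$ when $w=\Lambda'$. Write $\bK-\bK*\Pi_Q$ as the convolution of the first $m_0$ factors, the next $r-m_0-1$ factors, and $K_w^{\epsilon_r}-K_w^{\epsilon_r}*\Pi_Q$. Use \eqref{e:young}, Propositions \ref{p:smooth} and \ref{p:hua}, and the bound $\Lambda'\le\log N$. We find that
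\begin{equation}\label{e:minor}
N^\nu\|\bK-\bK*\Pi_Q\|_\infty\lesssim
\begin{cases}Q^{-c}&\text{if }w=1,\\(\log N)^rQ^{-c}&\text{if }w=\Lambda'.\end{cases}
\end{equation}
It remains to evaluate $\bK*\Pi_Q$.

\medskip
\textit{\textbf{Step 1:} The singular integral.}
Let $\sigma$ be the law of $F(t)$ for $t$ uniform in $[0,1]^r$. Let $\varphi_\varepsilon$ be normalized Lebesgue measure on $B_\varepsilon$, where $\varepsilon=Q^{-12}$. Fix $Q$, take $w=1$, dilate by $N^{-1}$, and let $N\to\infty$. Then $\bK$ tends weakly to $\sigma$. Also $\Pi_Q$ tends weakly to $\varphi_\varepsilon$, because $\sum_{b\mid q}\mu(q/b)=\one_{q=1}$. By \eqref{e:minor}, the measure $\sigma-\sigma*\varphi_\varepsilon$ has a density that is $O(Q^{-c})$.

Thus $\sigma$ has a bounded, compactly supported density $\fJ$, and
\begin{equation}\label{e:J}
\|\fJ-\fJ*\varphi_\varepsilon\|_\infty\lesssim Q^{-c}.
\end{equation}
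The function $\fJ*\varphi_\varepsilon$ has Lipschitz constant $O(\varepsilon^{-\nu})$, so we may take $\fJ$ to be H\"older continuous. By homogeneity, $J_N(\gamma)=N^{-\nu}\fJ(N^{-1}\circ\gamma)$.

\medskip
\textit{\textbf{Step 2:} The singular series.}
Let $s$ and $s_r$ be the laws on $\widehat\Gamma$ of $g(n)$ and $F(n)$, with variables uniform in $\Omega$. Let $\fS_q$ be the density of $s_r*\bc_q$. It is a function of period $q$.

For $q\ge3$, let $\pi$ be the restriction of the regular representation of $\Gamma/q\Gamma$ to the range of $\bc_q$. Take $Q=q-1$ and let $N\to\infty$. By \eqref{e:ram},
\[
\pi(\Pi_Q)\to\sum_{q'<q}\pi(\bc_{q'})=0 .
\]
So \eqref{e:smooth}, applied to the multiples of $b$, gives $\|\E_{n\bmod q}\one_{b\mid n}\pi(g(n))\|\lesssim q^{-c}$ for every $b\mid q$. Since $\one_{(n,q)=1}=\sum_{b\mid q}\mu(b)\one_{b\mid n}$, in both cases
\[
\|\pi(s)\|\lesssim\frac{q\,\tau(q)}{\phi(q)}\,q^{-c}\lesssim q^{-c/2}.
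\]
Each value of a measure on a finite group is bounded by its operator norm. Hence, once $r_0$ is large enough,
\begin{equation}\label{e:S}
\|\fS_q\|_\infty\lesssim q^{d-cr/2}\le q^{-2}.
\end{equation}
By \eqref{e:ram}, $s_r$ has the continuous density $\fS=\sum_q\fS_q$.

\medskip
\textit{\textbf{Step 3:} Counting in a ball and a residue class.}
Let $b\le Q$, $M=\varepsilon N$, and $y=N^{-1}\circ\gamma$. We may assume that $y$ is bounded, since otherwise all terms vanish. We have
\begin{equation}\label{e:count}
\#(b\Gamma\cap B_M)\cdot\bK*E_{b,M}(\gamma)=N^{-r}\sum_{\substack{n\in[N]^r,\ F(n)\equiv\gamma\ (\mathrm{mod}\ b)\\ F(n/N)\in yB_\varepsilon}}w(n_1)\cdots w(n_r).
\end{equation}
Let $\vartheta=1/N$ if $w=1$, and $\vartheta=\exp(-c\sqrt{\log N})$ if $w=\Lambda'$. Cut $(0,1]$ into $L=\lceil\vartheta^{-1/2}\rceil$ equal intervals. For each such interval $U$ and each residue $a$,
\[
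\frac1N\sum_{n\equiv a\ (\mathrm{mod}\ b),\ n/N\in U}w(n)=\frac1L\,\mathbb P_{n\in\Omega}(n\equiv a\ \mathrm{mod}\ b)+O(\vartheta).
\]
For the primes, this is the Siegel--Walfisz theorem.

Consider the cubes $U_1\times\dots\times U_r$ on which the condition $F(t)\in yB_\varepsilon$ changes. They are mapped by $F$ to within $O(1/L)$ of the boundary of $yB_\varepsilon$. As $\fJ$ is bounded, their total volume is $O(1/L)$. So \eqref{e:count} equals
\[
s_r(\gamma+b\widehat\Gamma)\,\sigma(yB_\varepsilon)+O(bL\vartheta+1/L).
\]
Now divide by $\#(b\Gamma\cap B_M)=(1+O(b/M))\,b^{-d}N^\nu|B_\varepsilon|$, and sum over $b$ and $q$ as in the definition of $\Pi_Q$. This gives
\begin{equation}\label{e:major}
N^\nu\,\bK*\Pi_Q(\gamma)=\Bigl(\sum_{q\le Q}\fS_q(\gamma)\Bigr)\,\fJ*\varphi_\varepsilon(y)+O\bigl(Q^{O(1)}\vartheta^{1/2}\bigr).
\end{equation}

\medskip
\textit{\textbf{Step 4:} The graded case.}
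Combine \eqref{e:minor}, \eqref{e:J}, \eqref{e:S} and \eqref{e:major}. If $w=1$, take $Q$ to be a small power of $N$. If $w=\Lambda'$, take $Q=(\log N)^B$ with $B$ large in terms of $A$ and $r$. This proves \eqref{e:main}.

\medskip
\textit{\textbf{Step 5:} The general case.}
Form the external direct sums $\tilde\fg=\bigoplus_k\fg_k$ and $\tilde\Gamma=\bigoplus_k\Gamma_k$, with the brackets $\fg_i\times\fg_j\to\fg_{i+j}$ inherited from $\fg$. Placing $Y_k$ in the $k$th summand defines a graded pair $(\tilde\Gamma,\tilde g)$, whose objects we mark with tildes. The sum of the components is a surjective homomorphism $\Phi\colon\tilde\fg\to\fg$. It satisfies $\Phi(\tilde g(n))=g(n)$ and $\Phi(\tilde B_M)=B_M$. Therefore
\[
R_N(\gamma)=\sum_{x\in\tilde\Gamma:\ \Phi(x)=\gamma}\tilde R_N(x).
\]

The lattice $\Gamma'=\Phi(\tilde\Gamma)$ has finite index in $\Gamma$. Both $R_N$ and $\fS$ vanish on $\Gamma\setminus\Gamma'$. Using $\Gamma'$ to normalize the measures divides $\fS$ by the index and multiplies $J_N$ by it. So we may assume that $\Gamma'=\Gamma$. Choose an additive splitting $\tilde\Gamma=\Gamma\oplus\mathcal L$, where $\mathcal L=\tilde\Gamma\cap\ker\Phi$. By Fubini's theorem, the densities exist, are continuous, and are given by
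\begin{equation}\label{e:fibre}
\fS(\gamma)=\int_{\mathcal L\otimes\widehat\Z}\tilde\fS(\gamma+x)\,dx,\qquad
J_N(\gamma)=N^{-\tilde\nu}\int_{\ker\Phi}\tilde\fJ\bigl(N^{-1}\circ(\gamma+x)\bigr)\,dx .
\end{equation}

Let $M\ge1$, and let $S$ be a section of $\tilde B_M$ parallel to $\ker\Phi$. Each fibre of $3\tilde B_M$ over $B_M$ contains a translate of $S$. Also $S-S$ lies in twice the central section. Hence
\begin{equation}\label{e:section}
|S|\lesssim M^{\tilde\nu-\nu},\qquad|\tilde B_M\cap\ker\Phi|\gtrsim M^{\tilde\nu-\nu}.
\end{equation}
It follows that $J_N\lesssim N^{-\nu}$, and that each fibre has $O(N^{\tilde\nu-\nu})$ lattice points in $\tilde B_{O(N)}$. So the error terms of the graded formula sum to the error in \eqref{e:main}.

In the main terms, write $\tilde\fS=\sum_q\tilde\fS_q$. By \eqref{e:S}, the terms with $q>N^{1/2}$ contribute $O(N^{r-\nu-1/2})$. For $q\le N^{1/2}$, split the fibre into cosets of $q\mathcal L$. On each coset $\tilde\fS_q$ is constant. The sum of $\tilde\fJ(N^{-1}\circ x)$ over the coset is a Riemann sum for the integral in \eqref{e:fibre}, and the integrand varies by $O(N^{-c})$ on each cell. Summing over $q$ with \eqref{e:S} gives $N^r\fS(\gamma)J_N(\gamma)+O(N^{r-\nu-c})$.
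\end{proof}

\begin{proof}[Proof of Corollary \ref{c:waring}]
We show that both factors of the main term are bounded below. Write $\fS^{(r)}$ for the singular series with $r$ variables. Since $\fS^{(r_0)}$ is continuous and nonzero, it is bounded below on some coset $x+q_0\widehat\Gamma$. Let $S$ be the image of $g(\Omega)$ in the finite group $\Gamma/q_0\Gamma$, so that $x\in S^{r_0}$ modulo $q_0$. The cardinality of $S^r$ is nondecreasing, and hence eventually constant. For large $r$, the inclusion $S^{r-r_0}x\subset S^r$ is therefore an equality. Since $\fS^{(r)}=s^{*(r-r_0)}*\fS^{(r_0)}$, we get $\fS^{(r)}(\gamma)\gtrsim1$ whenever $\gamma\in S^r$ modulo $q_0$. This is the congruence condition in the statement.

The polynomial map $\tilde F\colon\R^r\to\tilde\fg$ sends Lebesgue measure on $[0,1]^r$ to an absolutely continuous measure. By Sard's theorem it has full rank somewhere, and so outside a proper algebraic set. Let $t\in(0,1)^r$ be a point of full rank. By the implicit function theorem, $\tilde\fJ$ is bounded below on $\tilde F(t)+\tilde B_{2\eta}$ for some $\eta>0$. If $\gamma\in F(Nt)+B_{\eta N}$, then the fibre of $\tilde F(Nt)+\tilde B_{2\eta N}$ over $\gamma$ contains a translate of $\tilde B_{\eta N}\cap\ker\Phi$. By \eqref{e:fibre} and \eqref{e:section}, $J_N(\gamma)\gtrsim_t N^{-\nu}$. Now apply Theorem \ref{t:main}.
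\end{proof}

\begin{proof}[Proof of Corollary \ref{c:easier}]
The conclusion passes to homomorphic images. So we may replace the $a_i$ by the generators of a free nilpotent group, which is torsion-free, and then pass to the graded pair of Step 5.

Take $w=\Lambda'$ and $r=2r_0$, with alternating signs. The first half of the word $F$ has the same law as the inverse of the second half. Hence $\fS(0)$ and $\fJ(0)$ are integrals of squares of probability densities, and are positive. By continuity, $\fS$ is bounded below on some subgroup $q_0\Gamma$. Fix $\gamma\in q_0\Gamma$ and let $N\to\infty$. Then $N^{-1}\circ\gamma\to0$, so $R_N(\gamma)>0$ for large $N$, by \eqref{e:main}.

Thus every element of $q_0\Gamma$ is a product of $r$ factors $g(p)^{\pm1}$. The subgroup generated by the $g(p)$ is a finite union of cosets of $q_0\Gamma$. Fixing a word for one representative of each coset completes the proof.
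\end{proof}

\appendix
\section{Averages over Congruence Subgroups}

Here we prove \eqref{e:inv} and \eqref{e:pi}. The pair $(\Gamma,g)$ is graded, and $\bar\alpha(x)=\alpha(x+q\Gamma)$.

\begin{lemma}\label{l:ball}
Let $L,q\le M$, and let $\alpha$ be supported in $B_L$. Then both $\alpha*E_{q,M}$ and $E_{q,M}*\alpha$ are within $O(\|\alpha\|_1(L+q)/M)$ in $\ell^1$ of the function
\[
x\mapsto\frac{q^d}{|B_M|}\,\bar\alpha(x)\,\one_{B_M}(x).
\]
\end{lemma}

This gives \eqref{e:inv}, which is trivial when $L>M$ or $q>M$.

\begin{proof}
By linearity, take $\alpha=\one_y$. For $x\in B_M$ we have $|(yx)_k-x_k|\lesssim LM^{k-1}$. So the sets $y(q\Gamma\cap B_M)$ and $(y+q\Gamma)\cap B_M$ both lie in $(y+q\Gamma)\cap B_{M+O(L)}$. Each of these three sets has $(1+O((L+q)/M))\,q^{-d}|B_M|$ elements. This proves the claim for $\alpha*E_{q,M}$. Multiplication on the right is treated in the same way.
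\end{proof}

\begin{lemma}\label{l:pi}
The estimates \eqref{e:pi} hold.
\end{lemma}

\begin{proof}
Put $M=N/Q^{12}$, so that $M\ge Q^{12}$. We use the fact that the images of $E_{b,L}$ and $u_b$ modulo $q$ differ by $O(bq/L)$ in $\ell^1$. This holds because each coordinate is $b$ times a uniform element of an interval of length at least $L/b$.

Let $q\le Q$. By \eqref{e:ram}, the image of $\sum_{q'\le Q}\bc_{q'}$ modulo $q$ is the point mass at $0$. So the image of $\one_0-\Pi_Q$ has $\ell^1$ norm $O(Q^4/M)$. By \eqref{e:inv},
\[
\|E_{q,N/Q}*(\one_0-\Pi_Q)\|_1\lesssim\frac{Q^4}M+Q^2\,\frac{M+Q}{N/Q}\lesssim Q^{-8}.
\]

For the operator norm, put $L=M^{1/2}$. Let $b\mid q$. By Lemma \ref{l:ball}, both $E_{q,M}*E_{b,L}$ and $E_{b,L}*E_{q,M}$ are within $O(Q^2/L)$ of $E_{b,M}$ in $\ell^1$. Hence, for distinct $q,q'\le Q$,
\[
\bigl\|P_{q,M}*P_{q',M}-E_{q,M}*(P_{q,L}*P_{q',L})*E_{q',M}\bigr\|_1\lesssim Q^4/L .
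\]
The kernel $P_{q,L}*P_{q',L}$ is supported in $B_{O(L)}$ and has $\ell^1$ norm at most $Q^2$. Its image modulo $q'$ is within $O(Q^4/L)$ of that of $\bc_q*\bc_{q'}=0$. By \eqref{e:inv},
\[
\|P_{q,M}*P_{q',M}\|_1\lesssim Q^4/L\le Q^{-2}.
\]
The operators $\pi(P_{q,M})$ are self-adjoint, with norm at most $\tau(q)$. The Cotlar--Stein lemma now gives $\|\pi(\Pi_Q)\|\lesssim\max_{q\le Q}\tau(q)\lesssim_\varepsilon Q^\varepsilon$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{FFKLMS} J. Fornal, A. Fragkos, B. Krause, M. Lacey, H. Mousavi and Y.-C. Sun, \emph{The Wiener Wintner theorem along the primes}, arXiv:2601.10459, version of January 2026.

\bibitem{FK} J. Fornal and B. Krause, \emph{Double recurrence and almost sure convergence: primes and weighted theory}, arXiv:2603.22203.

\bibitem{GH} I. Glazer and Y. I. Hendel, \emph{On singularity properties of convolutions of algebraic morphisms -- the general case}, J. London Math. Soc. \textbf{103} (2021).

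\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012), 465--540.

\bibitem{HB} D. R. Heath-Brown, \emph{The ternary Goldbach problem}, Rev. Mat. Iberoamericana \textbf{1} (1985), 45--59.

\bibitem{Hu} Y.-Q. Hu, \emph{Waring's problem for locally nilpotent groups: the case of discrete Heisenberg groups}, preprint.

\bibitem{Hua} L.-K. Hua, \emph{Additive Theory of Prime Numbers}, Amer. Math. Soc., 1965.

\bibitem{IMMS1} A. D. Ionescu, \'A. Magyar, M. Mirek and T. Z. Szarek, \emph{Polynomial averages and pointwise ergodic theorems on nilpotent groups}, Invent. Math. \textbf{231} (2023); arXiv:2112.03322.

\bibitem{IMMS2} A. D. Ionescu, \'A. Magyar, M. Mirek and T. Z. Szarek, \emph{Polynomial sequences in discrete nilpotent groups of step 2}, arXiv:2212.14136.

\bibitem{IMW} A. D. Ionescu, \'A. Magyar and S. Wainger, \emph{Averages along polynomial sequences in discrete nilpotent Lie groups: singular Radon transforms}, in Advances in Analysis: The Legacy of Elias M. Stein, Princeton Univ. Press, 2014.

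\bibitem{KMTT} B. Krause, H. Mousavi, T. Tao and J. Ter\"av\"ainen, \emph{Pointwise convergence of bilinear polynomial averages over the primes}, arXiv:2409.10510.

\bibitem{LN} M. Larsen and D. Q. N. Nguyen, \emph{Waring's problem for unipotent algebraic groups}, Ann. Inst. Fourier \textbf{69} (2019).

\bibitem{Leng} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem{LSS} J. Leng, A. Sah and M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.

\bibitem{RS} F. Ricci and E. M. Stein, \emph{Harmonic analysis on nilpotent groups and singular integrals II}, J. Funct. Anal. \textbf{78} (1988), 56--84.

\bibitem{TT} T. Tao and J. Ter\"av\"ainen, \emph{Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions}, J. Eur. Math. Soc. \textbf{27} (2025); arXiv:2107.02158.

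\end{thebibliography}
\end{document}
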